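# Collapse of the Zakharov system along arbitrary closed curves and codimension-two submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and let $\Sigma\subset\mathbb R^d$ be any smooth closed orientable submanifold of codimension two. We construct finite-energy solutions of the Zakharov system, of arbitrarily high Sobolev regularity, that blow up in finite time exactly on $\Sigma$. No symmetry, analyticity or curvature condition is imposed. Thus finite-time blow-up occurs in every dimension $d\geq 3$, and every smooth knot or link in $\mathbb R^3$ is a blow-up set. We also obtain finite-time blow-up for the three-dimensional vector Zakharov system.

## 1. Introduction

The Zakharov system [Za] for $u:I\times\mathbb R^d\to\mathbb C$ and $n:I\times\mathbb R^d\to\mathbb R$ is

$$iu_t+\Delta u=nu,\qquad n_{tt}-\Delta n=\Delta|u|^2. \tag{Z}$$

### Previous results

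- **$d=2$.** Glangetas and Merle [GM] constructed self-similar blow-up. Kishimoto and Maeda [KM] transplanted it to finitely many points of $\mathbb T^2$. Ghoul, Liu and Masmoudi [GLM] proved its stability in the plane.
- **$d=3$.** Merle [M] showed that radial solutions of negative energy blow up in finite or infinite time. Finite-time blow-up was established only recently. Yin [Y] constructed smooth radial solutions collapsing at one point, and Liu [L] excluded the infinite-time alternative in Merle's theorem.
- **$d=4$.** Krieger and Schmid [KS] constructed radial one-point blow-up of finite regularity, under numerical nondegeneracy assumptions.

To our knowledge, no finite-energy solution was known to blow up in finite time when $d\ge5$. In no dimension was one known to blow up on a set of positive dimension.

For nonlinear Schrödinger equations, blow-up on circles and spheres is due to Raphaël [R], Raphaël and Szeftel [RS], Zwiers [Zw], and Holmer and Roudenko [HR]; see also Godet [G]. In these works the singular set is an orbit of a symmetry of the solution. Cazenave, Han and Martel [CHM] obtained arbitrary compact blow-up sets by an ODE mechanism, for an equation that does not conserve mass. We know of no earlier construction of blow-up on a general curve for a mass-conserving Schrödinger equation or system.

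### The planar profile

We use the following result of [GM]; for the decay estimates in this form see [KM, Proposition 1]. After rescaling, it says that for every large $\omega>0$ there are smooth radial functions $P>0$ and $V$ on $\mathbb R^2$ with

$$(-\Delta+\omega+V)P=0,\qquad (y\cdot\nabla+2)(y\cdot\nabla+3)V-\Delta V=\Delta P^2. \tag{1.1}$$

All derivatives of $P$ decay exponentially, and $|\partial^\alpha V|\lesssim\langle y\rangle^{-3-|\alpha|}$. Fix such a profile and put $M=\|P\|_2^2$.

### New results

Since (Z) is invariant under $(u,n)(t)\mapsto(\bar u,n)(T-t)$, we may place the blow-up at $t\downarrow0$.

**Theorem 1.** *Let $d\ge3$ and $s\in\mathbb N$. Let $\Sigma\subset\mathbb R^d$ be a nonempty, smooth, compact, orientable, embedded submanifold of codimension two without boundary. There are $T>0$ and a solution of (Z) with*

$$(u,n,n_t)\in C\big((0,T];H^{s+2}\times H^{s+1}\times(H^s\cap\dot H^{-1})\big)$$

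*having the following properties. Let $r=\operatorname{dist}(x,\Sigma)$, let $\chi$ be a cutoff to a thin tube around $\Sigma$, and set*

$$u_0=\frac{\chi}{t}\,e^{i(r^2/4-\omega)/t}P\Big(\frac rt\Big),\qquad n_0=\frac{\chi}{t^2}\,V\Big(\frac rt\Big).$$

*(i) As $t\downarrow0$,*

$$\|u-u_0\|_2+t\|\nabla(u-u_0)\|_2+t\|u-u_0\|_\infty+t\|n-n_0\|_2\lesssim t^{1/2}.$$

*(ii) On $\{r>r_0\}$, for any $r_0>0$, $u(t)\to0$ in $H^{s+2}$ and $(n,n_t)(t)$ converges in $H^{s+1}\times H^s$.*

*The same holds with $u_0$ replaced by $\gamma u_0$, where $\gamma:\Sigma\to S^1$ is any harmonic map, extended to be constant on normal discs.*

In particular $t|u(t,x)|\to P(0)$ at every $x\in\Sigma$, so the blow-up set is exactly $\Sigma$. Moreover

$$|u(t)|^2dx\rightharpoonup M\,d\mathrm{vol}_\Sigma,\qquad t\|\nabla u(t)\|_2\to|\Sigma|^{1/2}\|\nabla P\|_2,\qquad t\|n(t)\|_2\to|\Sigma|^{1/2}\|V\|_2 .$$

The conserved mass is $M|\Sigma|$. Dilating $\Sigma$ gives the first corollary.

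**Corollary 2.** *In every dimension $d\ge3$, (Z) has classical finite-energy solutions of any prescribed positive mass that blow up in finite time.*

**Corollary 3.** *For every $\alpha>0$ and $s\in\mathbb N$, the vector Zakharov system on $\mathbb R^3$,*

$$i\mathbf E_t+\nabla(\nabla\cdot\mathbf E)-\alpha\,\nabla\times\nabla\times\mathbf E=n\mathbf E,\qquad n_{tt}-\Delta n=\Delta|\mathbf E|^2,$$

*has a solution in the class of Theorem 1 that blows up in finite time on a circle.*

The regularity is arbitrary but finite, since the solution may depend on $s$. We make no stability claim. The field in Corollary 3 is divergence free, so that result does not address the electrostatic limit $\alpha=\infty$.

### Method

We start from the idea of Zwiers [Zw]: place a planar blow-up in each normal plane of a codimension-two set, and treat curvature as a lower-order effect. As in [Zw], good control of the remainder in a low norm pays for losses in high norms.

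Without symmetry, different normal planes interact. For motivation only, drop the lower-order terms in (5.4)–(5.6) below. An eigenmode of $-\Delta_\Sigma$ with eigenvalue $\lambda$ then has growth rates $\kappa$, per unit of $\log t$, given by

$$\kappa^2(\kappa^2+t^2\lambda^2)\approx c_0\lambda .$$

These rates reach the size $t^{-1/3}$. One therefore cannot expect to integrate from the singular time with only a polynomial loss.

Our main new ingredient is a Carleman estimate (Section 5). By duality it gives a right inverse of the linearized operator with polynomial loss, despite this instability. We apply that inverse to an approximate solution of infinite order.

Several devices are borrowed.

- High-order approximation followed by a linear theory with polynomial loss goes back to [KST].
- The elliptic response of $u$ to $n$ is used in [KS, GLM].
- Logarithmic expansions with a modulated phase, solved by analytic Fredholm theory, appear for point collapse in [Y].
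- The correction by finite propagation speed follows [KM].
- The treatment of derivative loss follows [OT].
- Deducing solvability from a Carleman estimate is classical [H].

## 2. Notation

Fix a smooth function $0\le\zeta\le1$, compactly supported in $[0,2)$, with $\zeta=1$ on $[0,1]$. Unlabelled norms and inner products are those of $L^2$.

Put $H_0=-\Delta_y+\omega+V$. Since $P>0$ and $V$ decays, $H_0\ge0$ has kernel $\mathbb CP$ and a spectral gap. Let $\Pi$ be the orthogonal projection onto $P^\perp$. The operator $H_0^{-1}\Pi$ gains two derivatives and preserves the Schwartz class.

A closed orientable submanifold of codimension two in $\mathbb R^d$ has trivial normal bundle, since its normal Euler class vanishes. Choose an orthonormal normal frame and write

$$x=\sigma+z_1\mathbf n_1(\sigma)+z_2\mathbf n_2(\sigma),\qquad\sigma\in\Sigma .$$

The *tube* is $\{|z|<4\delta\}$. Here $\delta$ is so small that these are coordinates near its closure and $8\delta^2\le\omega$. Set

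$$\chi=\zeta(|z|/\delta),\qquad y=z/t,\qquad \rho=t+\operatorname{dist}(x,\Sigma),\qquad \tau=t\partial_t\ \text{ at fixed }(\sigma,y).$$

We have $dx=J\,d\sigma\,dz$ with $J=1+\mathbf h(\sigma)\cdot z+O(|z|^2)$. In local coordinates on $\Sigma$, the fields

$$X_j=\partial_{\sigma_j}-(\partial_j\mathbf n_1\cdot\mathbf n_2)(z_1\partial_{z_2}-z_2\partial_{z_1})$$

are orthogonal to the normal discs. Hence

$$|\nabla f|^2=|\nabla_zf|^2+|\nabla_hf|^2,\qquad |\nabla_hf|^2=\mathsf g^{jk}(\sigma,z)X_jf\,X_k\bar f,$$

where $\mathsf g^{jk}(\sigma,0)$ is the inverse metric of $\Sigma$. Accordingly $\Delta=\Delta_\perp+\Delta_h$, with $\Delta_\perp=J^{-1}\nabla_z\cdot J\nabla_z$ and $\Delta_h=\operatorname{div}\nabla_h$. Put

$$B=\Delta-\Delta_z=\nabla_z\log J\cdot\nabla_z+\Delta_h,\qquad \pi(f)(\sigma)=\int fJ\,dz .$$

For $f$ supported in the tube, $\partial_j\pi(f)=\pi(X_jf+fX_j\log J)$.

Finally let $\mathbf a=-i\bar\gamma\nabla\gamma$. Harmonicity of $\gamma$ means that $\operatorname{div}_\Sigma\mathbf a=0$ on $\Sigma$. The case $\gamma\ne1$ is needed only for Corollary 3.

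## 3. A formal solution

### 3.1. The planar resolvent

Let $\mathcal S^\beta$ be the Fréchet space of functions on $\mathbb R^2$ satisfying $|\partial^\alpha v|\lesssim_{\alpha,\epsilon}\langle y\rangle^{\beta-|\alpha|+\epsilon}$ for all $\alpha$ and all $\epsilon>0$. Let $\Omega_F(t,y)$ be the planar free wave with data $(0,F)$. Define

$$L_\kappa=(\kappa-2-y\cdot\nabla)(\kappa-3-y\cdot\nabla)-\Delta,\qquad R(\kappa)F(y)=\int_0^1r^{1-\kappa}\,\Omega_F(1-r,ry)\,dr .$$

One has

$$(\partial_t^2-\Delta_z)\big[t^{\kappa-2}v(z/t)\big]=t^{\kappa-4}(L_\kappa v)(z/t).$$

For $\operatorname{Re}\kappa<2$, the function $t^{\kappa-2}(R(\kappa)F)(z/t)$ is the Duhamel integral from $t=+\infty$ of the source $t^{\kappa-4}F(z/t)$. Thus $L_\kappa R(\kappa)F=F$.

For smooth $F$, Taylor expansion at $r=0$ continues $R(\kappa)F$, and this identity, meromorphically to $\mathbb C$. The poles are simple and lie at $\kappa=2,3,\dots$. The residues are polynomials of degree at most $\kappa-2$.

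Since $\|\Omega_F(t)\|\le t\|F\|$, we also have $\|R(\kappa)\|_{L^2\to L^2}\le(1-\operatorname{Re}\kappa)^{-2}$ for $\operatorname{Re}\kappa<1$. Put

$$\mathcal Kv=-2PH_0^{-1}\Pi(Pv).$$

The operator $\Delta\mathcal K$ is bounded on $L^2$ and maps each $\mathcal S^\beta$ to the Schwartz class. So in some left half-plane,

$$\mathcal R(\kappa)=(I-R\Delta\mathcal K)^{-1}R=R+R(I-\Delta\mathcal KR)^{-1}\Delta\mathcal KR \tag{3.1}$$

is a bounded holomorphic family of operators on $L^2$, given by a Neumann series.

**Lemma 3.1.** *The last expression in (3.1), applied to $G\in\mathcal S^\beta$, is meromorphic on $\mathbb C$, and $(L_\kappa-\Delta\mathcal K)\mathcal R(\kappa)G=G$. For each integer $k\ge1$, the Laurent coefficients of $\mathcal R$ at $\kappa=k$ map $\mathcal S^{k-2}$ continuously into itself.*

*Proof.* We first prove the mapping property for $R$. Let $F\in\mathcal S^{k-2}$. By Poisson's formula, $\Omega_F(t)$ is bounded in $\mathcal S^{k-2}$ for $0\le t\le1$. On a small circle $|\kappa-k|=\epsilon$, split the regularized integral

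$$\partial^\alpha R(\kappa)F=\int_0^1r^{1-\kappa+|\alpha|}(\partial^\alpha\Omega_F)(1-r,ry)\,dr$$

at $r=\langle y\rangle^{-1}$.

In the first part substitute $r=r'/\langle y\rangle$. The last factor is then bounded in $C^\infty_{r'}[0,1]$, uniformly in $y$. So this part is $O(\langle y\rangle^{\operatorname{Re}\kappa-2-|\alpha|})$. In the second part, the symbol bounds give $O(\langle y\rangle^{k-2-|\alpha|+2\epsilon})$. Cauchy's formula proves the claim for $R$.

Next let $F\in H^j$, with $j$ large and $\operatorname{Re}\kappa<j-2$. For $j-3\le|\alpha|\le j+1$, the displayed integral converges in $L^2$. For smaller $|\alpha|$, Taylor's formula with remainder of order $j-3-|\alpha|$ and Sobolev embedding bound it by $C\langle y\rangle^{j-3}\|F\|_{H^j}$ away from the poles.

Thus $R:H^j\to\langle y\rangle^jH^{j+1}$ is meromorphic with finite-rank residues. Consequently $\Delta\mathcal KR$ maps $H^j$ into $\langle y\rangle^{-l}H^{j+1}$ for every $l$, and is compact on $H^j$.

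Far to the left, $I-\Delta\mathcal KR$ is injective by the $L^2$ bound. The meromorphic Fredholm theorem [ReS, Theorem XIII.13] shows that its inverse is meromorphic on $H^j$. Since $j$ is arbitrary and

$$(I-\Delta\mathcal KR)^{-1}=I+\Delta\mathcal KR\,(I-\Delta\mathcal KR)^{-1},$$

the Laurent coefficients of the inverse preserve the Schwartz class. The lemma now follows from (3.1) and $L_\kappa R=I$. ∎

Define

$$\Gamma(\kappa)=\frac2M\langle\mathcal R(\kappa)\Delta P^2,P^2\rangle,\qquad \mathsf d(\kappa,\lambda)=\kappa(\kappa-1)+\lambda\Gamma(\kappa). \tag{3.2}$$

The function $\Gamma$ is meromorphic, and bounded in a left half-plane. Hence $\mathsf d(\cdot,\lambda)\not\equiv0$ for every $\lambda$.

### 3.2. The expansion

We look for

$$u=\gamma\,t^{-1}e^{i(|z|^2/4-\omega+\vartheta(t,\sigma))/t}\,p(t,\sigma,y),\qquad n=t^{-2}v(t,\sigma,y), \tag{3.3}$$

with $v$ and $\vartheta$ real. Put $\beta=\nabla\vartheta+t\mathbf a$. Then (Z) becomes $E_1=E_2=0$, where

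$$\begin{aligned}
E_1={}&H_0p+\big(v-V+(\tau-1)\vartheta+|\beta|^2\big)p-t^2Bp\\
&-it\big(\tau p+\tfrac12(z\cdot\nabla_z\log J)p+2\beta\cdot\nabla_hp+p\operatorname{div}\beta\big),\\
E_2={}&L_\tau v-\Delta_y|p|^2-t^2B(v+|p|^2).
\end{aligned}$$

Integration by parts in $y$ gives the local conservation of mass:

$$\operatorname{Im}\int\bar pE_1J\,dy=-tE_3, \tag{3.4}$$

where

$$E_3=\tfrac12\tau\!\int|p|^2J\,dy+\int\operatorname{div}(\beta|p|^2)J\,dy+t\operatorname{Im}\int\bar p\,\Delta_hp\,J\,dy .$$

A *term of order $k$* is $t^k$ times a polynomial in $\log t$ whose coefficients are smooth functions of $(\sigma,y)$. All geometric coefficients are Taylor expanded in $z=ty$.

**Proposition 3.2.** *There are formal series*

$$p=P+\sum_{k\ge1}p_k,\qquad v=V+\sum_{k\ge1}v_k,\qquad \vartheta=\sum_{k\ge2}\vartheta_k$$

*solving $E_1=E_2=0$. The terms with index $k$ have order $k$. The coefficients of $p_k$ are Schwartz in $y$, those of $v_k$ lie in $\mathcal S^{k-2}$, and those of $L_\tau v_k$ lie in $\mathcal S^{k-4}$, all smoothly in $\sigma$. Moreover $p_1$ is real and odd in $y$, and*

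$$H_0\operatorname{Im}p_2=t\big(\tau p_1+\tfrac12t(\mathbf h\cdot y)P\big). \tag{3.5}$$

*Proof.* By (1.1), $E_1,E_2,E_3$ vanish at order zero. Suppose they vanish through order $k-1$. Seek $p_k=\alpha_kP+p_k^\perp$, with $\alpha_k(t,\sigma)$ real and $p_k^\perp\perp P$. At order $k$ the equations are

$$\begin{aligned}
H_0p_k^\perp+(v_k+(\tau-1)\vartheta_k)P&=F,\\
L_\tau v_k-2\Delta(\alpha_kP^2+P\operatorname{Re}p_k^\perp)&=G,\\
\tau\alpha_k+\Delta_\Sigma\vartheta_k&=e_2 .
\end{aligned}$$

The right sides depend only on earlier terms, and $F$ is Schwartz.

The coefficients of $G$ lie in $\mathcal S^{k-4}$. Indeed, its terms that are not Schwartz arise from $t^2Bv_j$. The first-order normal part of $t^2B$ raises the order in $t$ by one and lowers the symbol order by one. The part $t^2\Delta_h$ raises the order in $t$ by two and preserves the symbol order. Each Taylor factor $ty$ raises both by one.

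By (3.4) and the induction hypothesis, $\operatorname{Im}F\perp P$. We may therefore put $p_k^\perp=H_0^{-1}\Pi(F-v_kP)$. What remains is the real system

$$\begin{aligned}
(L_\tau-\Delta\mathcal K)v_k&=2\alpha_k\Delta P^2+G',\\
(\tau-1)\vartheta_k+M^{-1}\langle v_k,P^2\rangle&=e_1,\\
\tau\alpha_k+\Delta_\Sigma\vartheta_k&=e_2,
\end{aligned}\tag{3.6}$$

with known data and with $G'-G$ Schwartz.

We have $t^k(\log t)^j=\operatorname{Res}_{\kappa=k}\,t^\kappa j!(\kappa-k)^{-j-1}$. So it suffices to solve (3.6) with $\tau$ replaced by $\kappa$, in Laurent series at $k$. We then multiply by $t^\kappa$ and take residues and real parts.

Lemma 3.1 solves the first equation. On the eigenspace $-\Delta_\Sigma=\lambda$, the other two become

$$(\kappa-1)\vartheta+\Gamma(\kappa)\alpha=\text{known},\qquad \kappa\alpha-\lambda\vartheta=\text{known}.$$

The determinant is $\mathsf d(\kappa,\lambda)$. Write

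$$\mathsf d=\sum_{j\ge j_0}(a_j+\lambda b_j)(\kappa-k)^j,\qquad (a_{j_0},b_{j_0})\ne(0,0).$$

Except for at most one $\lambda$, the function $1/\mathsf d$ has a fixed order at $k$, and its Laurent coefficients are rational in $\lambda$. For the exceptional $\lambda$ its pole still has finite order. Each Laurent coefficient thus grows at most polynomially on the spectrum, and so acts on $C^\infty(\Sigma)$. This closes the induction.

For $k=1$, the data $F=t\mathbf h\cdot\nabla P$ and $G=t\mathbf h\cdot\nabla(V+P^2)$ are real and odd. Also $e_1=e_2=0$, by parity and $\operatorname{div}_\Sigma\mathbf a=0$. The planar operators preserve parity. Hence $\alpha_1=\vartheta_1=0$, and $p_1$ is real and odd. Finally, (3.5) is the imaginary part of $E_1=0$ at order two, because $X_jP=0$. ∎

## 4. An approximate solution

Write $f=\mathcal O(t^a)$ if $f=t^{-1}F(t,\sigma,z/t)$ is supported in $|z|\le2\delta$ and every $t^{-a}\tau^j\partial_\sigma^\alpha F$ is bounded in the Schwartz class.

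Such an $f$ has $L^2$ norm $O(t^a)$ on each normal disc, and $\|f\|_\infty\lesssim t^{a-1}$. The operators $t\partial_t$, $t\nabla_z$, $X_j$ and multiplication by $z/t$ preserve the class.

**Proposition 4.1.** *For some small $T_0$ there are smooth functions $U$ and $N$ on $(0,T_0]\times\mathbb R^d$, compactly supported in $x$, with $N$ real, such that*

$$N_{tt}-\Delta N=\Delta|U|^2,\qquad \mathfrak r:=iU_t+\Delta U-NU=\mathcal O(t^\infty).$$

*We have $\|U\|_\infty\lesssim t^{-1}$, and each derivative of $U$ or $N$ is bounded by a power of $t^{-1}$. The pair $(U,N)$ satisfies (i) and (ii) of Theorem 1 for every $s$.*

*Proof.* Sum $p$ and $\vartheta$ asymptotically by Borel's procedure, using cutoffs $\zeta(t/\epsilon_k)$. Let $U$ be $\chi$ times the resulting function $u$ in (3.3).

The series for $n$ needs more care. Let $\mathcal A^l$ consist of the functions on the tube with

$$|(t\partial_t)^j\partial_\sigma^\alpha\partial_z^{\alpha'}f|\lesssim t^{-\epsilon}\rho^{\,l-|\alpha'|}\quad\text{for all }j,\alpha,\alpha'\text{ and all }\epsilon>0.$$

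Let $\widetilde{\mathcal A}^l=\{f\in\mathcal A^l:f_{tt}\in\mathcal A^{l-2}\}$. With $v_0=V$, Proposition 3.2 gives $t^{-2}v_k\in\widetilde{\mathcal A}^{k-2}$.

Put $\phi_\epsilon=\zeta(t/\epsilon)\zeta(|z|/\epsilon)$. It is supported where $\rho\le4\epsilon$, and its time derivatives are supported where $t\approx\rho$. So for $f\in\widetilde{\mathcal A}^l$ we have $\phi_\epsilon f\to0$ in $\widetilde{\mathcal A}^{l-1}$ as $\epsilon\to0$, while $(1-\phi_\epsilon)f\in\bigcap_j\widetilde{\mathcal A}^j$. If $\epsilon_k\to0$ fast enough, then

$$N^\flat=t^{-2}\Big(V+\sum_{k\ge1}\phi_{\epsilon_k}v_k\Big)$$

satisfies $N^\flat-t^{-2}\sum_{k<j}v_k\in\widetilde{\mathcal A}^{j-2}$ for all $j$. The formal identity $E_2=0$ now gives

$$f:=(\partial_t^2-\Delta)(\chi N^\flat)-\Delta|U|^2\in\bigcap_l\mathcal A^l .$$

Here we used that $\rho\approx1$ on the support of $\nabla\chi$.

In particular $f\in L^1_tH^j_x$ for all $j$. Solve $(\partial_t^2-\Delta)N^\sharp=-f$ with zero data at $t=0$. The backward light cone of $(t,x)$ lies in $\{\rho\le\rho(t,x)\}$. Local energy estimates and Sobolev embedding therefore bound all spatial derivatives of $N^\sharp$ and $N^\sharp_t$ by $C_l\rho^l$, for every $l$. The equation bounds the higher time derivatives. Thus $N^\sharp\in\bigcap_l\mathcal A^l$ in the tube.

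Set $N=\chi N^\flat+N^\sharp$. The wave equation holds exactly. Since $\rho^l\lesssim t^l\langle y\rangle^l$ and $p$ is Schwartz, the formal identity $E_1=0$ gives $\mathfrak r=\mathcal O(t^\infty)$.

Property (i) follows from the expansions and from $N-n_0\in\mathcal A^{-1}$ in the tube. Away from $\Sigma$, we have $U=O(t^\infty)$ and $N_{tt}=\Delta N+\Delta|U|^2=O(t^{-1/2})$ in every Sobolev norm. Integrating in time gives (ii). ∎

We next remove the phase of $U$. A small correction to the phase eliminates logarithms that would otherwise spoil the energy estimate. For a real function $S$ put

$$\Psi=e^{-iS}U,\qquad D=\partial_t+2\nabla S\cdot\nabla+\Delta S,$$

$$W=N+S_t+|\nabla S|^2,\qquad H=-\Delta+W .$$

Then $e^{-iS}(i\partial_t+\Delta-N)e^{iS}=iD-H$. We choose

$$S=\frac{\Phi-\omega+\tilde\chi\vartheta}{t}+S',\qquad S'=\zeta\Big(\frac{|y|}{|\log t|^{1/2}}\Big)\frac{\operatorname{Im}p_2}{P},$$

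where $\tilde\chi=\zeta(|z|/2\delta)$ and $\Phi=\tilde\chi|z|^2/4$.

**Lemma 4.2.** *We have*

$$\Psi=\chi\gamma t^{-1}(P+p_1)+\mathcal O(t^{3/2}),\qquad D\Psi=\mathcal O(1),\qquad H\Psi=iD\Psi+\mathcal O(t^\infty), \tag{4.1}$$

$$t^2W=\omega+\chi V(y)+|\nabla\Phi|^2-\Phi+O(t^{1/2}), \tag{4.2}$$

$$|\nabla S|\lesssim\rho/t,\qquad|\nabla^2S|\lesssim t^{-1},\qquad|\Delta^2S|+|W_t+2\nabla S\cdot\nabla W|\lesssim t^{-3}. \tag{4.3}$$

*On $|z|\le2\delta$ we have $|\nabla\Phi|^2=\Phi$ and $\nabla_hS=O(t^{1/2})$. Multiplication by $\nabla S$ preserves the classes $\mathcal O(t^a)$. For a fixed $F(\sigma,y)$, Schwartz in $y$, we have $tD(\chi t^{-1}F)=\mathcal O(t^{1/2})$.*

*Proof.* Harnack's inequality gives $P\gtrsim e^{-C|y|}$. Hence $S'$, like $\vartheta$, is $O(t^{2-\epsilon})$ for every $\epsilon>0$, together with all its derivatives in $\tau,\sigma,y$. For $F$ bounded in the Schwartz class with all its $\tau,\sigma$ derivatives, direct calculation gives

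$$tD(\chi t^{-1}F)=\chi t^{-1}\Big[\tau F+\tfrac12t(\mathbf h\cdot y)F+t^{-1}\big(2\nabla_yS'\cdot\nabla_yF+F\Delta_yS'\big)\Big]+\mathcal O(t^{3/2}).$$

Every assertion except $D\Psi=\mathcal O(1)$ follows from these facts and the construction of $U$ and $N$.

For the remaining assertion take $F=\gamma e^{-iS'}p$. We have $2\nabla S'\cdot\nabla P+P\Delta S'=-H_0(S'P)$. By (3.5), the bracket equals

$$\gamma\,t^{-1}H_0\Big[\big(1-\zeta(|y|/|\log t|^{1/2})\big)\operatorname{Im}p_2\Big]+O(t^{3/2}).$$

The coefficients of $p_2$ are Schwartz, so the cutoff gains every negative power of $|\log t|$. The bracket is therefore $O(t)$ in all the required seminorms. ∎

Since $p_1$ and $\mathbf h\cdot y$ are odd, (4.1) gives

$$\pi(|\Psi|^2)=M+O(t^{3/2}),\qquad t^4\pi\big(|\nabla_z|\Psi|^2|^2\big)=\|\nabla P^2\|^2+O(t^{3/2}). \tag{4.4}$$

These estimates may be differentiated in $\sigma$. Put $c_0=2\|\nabla P^2\|^2/M>0$.

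## 5. The Carleman estimate

We seek $u=U+w$ and $n=N+\operatorname{div}\xi$, where $\xi$ is a real vector field. For $Y=(w,\xi)$ set

$$\mathcal LY=\Big(2(iw_t+\Delta w-Nw-U\operatorname{div}\xi),\ \ -\xi_{tt}+\Delta\xi+2\nabla\operatorname{Re}(\bar Uw)\Big).$$

This operator is formally symmetric for the real $L^2_{t,x}$ pairing. The system (Z) holds if

$$\mathcal LY=\big(2w\operatorname{div}\xi-2\mathfrak r,\ -\nabla|w|^2\big). \tag{5.1}$$

**Proposition 5.1.** *There are arbitrarily large $K$ for which there exist $T_K,C_K>0$ such that*

$$\|t^KY\|_{L^2_tL^2_x}\le C_K\|t^{K-2}\mathcal LY\|_{L^2_tH^1_x}\qquad\text{for all }Y\in C_c^\infty((0,T_K);H^\infty).$$

The proof occupies this section. Write $\mathcal LY=F=(F_1,F_2)$, and put

$$\psi=e^{-iS}w,\qquad m=\operatorname{div}\xi,\qquad\varrho=\operatorname{Re}(\bar\Psi\psi),\qquad f=\tfrac12e^{-iS}F_1 .$$

Then

$$iD\psi=H\psi+m\Psi+f,\qquad \xi_{tt}-\Delta\xi=2\nabla\varrho-F_2. \tag{5.2}$$

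Decompose $\psi=c(t,\sigma)\Psi+g$ with $\pi(\bar\Psi g)=0$, and define

$$\mathsf e^2=\|c\|_{H^1(\Sigma)}^2+\|\nabla g\|^2+t^{-2}\|g\|^2+\|\xi_t\|^2+\|\nabla\xi\|^2,\qquad\mathsf f=t^{-1}\|F\|_{H^1}.$$

Thus $\|\psi\|+t\|\nabla\psi\|\lesssim\mathsf e$ and $t^{-1}\|f\|+\|\nabla f\|\lesssim\mathsf f$. Until Section 5.4, implicit constants do not depend on $K$.

### 5.1. Equations on $\Sigma$

Define real functions $A,b,\mu$ of $(t,\sigma)$ by

$$tA+ib=M^{-1}\pi(\bar\Psi\psi),\qquad\mu=M^{-1}t\,\pi(m|\Psi|^2).$$

By (4.4), $\|tA+ib-c\|_{H^1}\lesssim t^{3/2}\mathsf e$.

On $\Sigma$ we use the norms $\|\varphi\|_{(j)}=\|(1-t^2\Delta_\Sigma)^{j/2}\varphi\|$. If $h=\mathcal O(1)$, then $\|\nabla^j(h\varphi)\|\lesssim t^{-j}\|\varphi\|_{(j)}$ for $j\le2$. Since $m=\operatorname{div}\xi$, duality gives

$$\|\pi(mh)\|\lesssim\mathsf e,\qquad\|\pi(mh)\|_{(-1)}\lesssim t^{-1}\|\xi\|,\qquad\|\tau\pi(mh)\|_{(-1)}\lesssim\mathsf e. \tag{5.3}$$

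**Lemma 5.2.** *The following estimates hold:*

$$\|(\tau+1)A+\Delta_\Sigma b+2t\operatorname{div}_\Sigma(A\mathbf a)\|_{H^{-1}}\lesssim t^{1/2}(\mathsf e+\mathsf f), \tag{5.4}$$

$$\|\mu-t^2\Delta_\Sigma A+\tau b\|_{(-1)}\lesssim t^{1/2}(\mathsf e+\mathsf f), \tag{5.5}$$

$$\|\tau^2\mu+c_0A\|_{(-2)}\lesssim\mathsf e+\mathsf f. \tag{5.6}$$

*Proof.* Let $\varphi(\sigma)$ be real. By (5.2) and (4.1),

$$i\partial_t\!\int\bar\Psi\psi\varphi=\int\nabla\varphi\cdot\big(\bar\Psi\nabla\psi-\psi\nabla\bar\Psi+2i\bar\Psi\psi\nabla S\big)+\int m|\Psi|^2\varphi+O\big(t(\mathsf e+\mathsf f)\|\varphi\|\big).$$

Only $\nabla_h$ enters the first integral on the right. The term containing $\nabla S$ is $O(t^{1/2}\mathsf e\|\varphi\|_{H^1})$.

The contribution of $g$ is $O(t\mathsf e\|\varphi\|_{H^1})$. Indeed, $\mathsf g^{jk}(\sigma,z)-\mathsf g^{jk}(\sigma,0)=O(|z|)$, and differentiating $\pi(\bar\Psi g)=0$ gives $\|\pi(\bar\Psi X_kg)\|\lesssim\|g\|$.

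By (4.1), the contribution of $c\Psi$ is

$$M\int_\Sigma\nabla\varphi\cdot(\nabla c+2ic\,\mathbf a)+O(t^{1/2}\mathsf e\|\varphi\|_{H^1}).$$

Thus $\tilde c=tA+ib$ satisfies

$$i\tilde c_t+\Delta_\Sigma\tilde c+2i\operatorname{div}_\Sigma(\tilde c\,\mathbf a)=\mu/t+O_{H^{-1}}\big(t^{1/2}(\mathsf e+\mathsf f)\big).$$

The imaginary part is (5.4). The real part, multiplied by $t$, gives (5.5), because $t\|\cdot\|_{(-1)}\le\|\cdot\|_{H^{-1}}$ and $\|b\|_{H^1}\lesssim\mathsf e$.

For (5.6), let $h=t|\Psi|^2/M=\mathcal O(1)$. Differentiate $\mu=\pi(mh)$ twice, using $m_{tt}=\Delta m+2\Delta\varrho-\operatorname{div}F_2$. Terms in which a time derivative falls on $h$ are bounded as in (5.3). The terms from $\Delta m$, from $F_2$, and from $\operatorname{Re}(\bar\Psi g)$ are bounded directly by duality. This leaves

$$\langle\tau^2\mu,\varphi\rangle=-2t^2\int\nabla(\operatorname{Re}c\,|\Psi|^2)\cdot\nabla(h\varphi)+O\big((\mathsf e+\mathsf f)\|\varphi\|_{(2)}\big).$$

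The $\nabla_h$ part of the main term is $O(t\|c\|_{H^1}\|\varphi\|_{H^1})$. By (4.4), its $\nabla_z$ part is $-c_0\langle A,\varphi\rangle+O(t^{1/2}\mathsf e\|\varphi\|)$. ∎

### 5.2. The energy

For a large fixed constant $C_0$, put

$$\mathcal E=\langle H\psi,\psi\rangle+C_0\|\psi\|^2+\tfrac12\|\xi_t\|^2+\tfrac12\|\nabla\xi\|^2+2\int m\varrho .$$

**Lemma 5.3.** *There are $c_1>0$ and a real $h'=\mathcal O(1)$ such that, with $\mu'=\pi(mh')$,*

$$\mathcal E\ge c_1\mathsf e^2+2M\langle\mu,A\rangle-C\mathsf e\,t^{-1}\|\xi\|, \tag{5.7}$$

$$\tau\mathcal E=\langle\mu',A\rangle+O(\mathsf e^2+\mathsf e\mathsf f). \tag{5.8}$$

*Proof.* **Lower bound.** Put $H_\perp=-\Delta_\perp+W$. By (4.1), $H_\perp\Psi=H\Psi+\Delta_h\Psi=\mathcal O(1)$. Hence, integrating over the tube,

$$\int|\nabla_z\psi|^2+W|\psi|^2=\int|\nabla_zg|^2+W|g|^2+O(\|\psi\|^2).$$

On each normal disc use a quadratic partition of unity at $|z|\approx\sqrt t$. The localization error is $O(t^{-1})\int|g|^2$.

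On the inner piece, $J=1+o(1)$ and $t^2W=\omega+V+o(1)$. The component of this piece along $P$ has norm $o(1)$ times the norm of $g$ on the disc. So the spectral gap of $H_0$ applies.

On the outer piece, and outside the tube, $W\ge\omega/(3t^2)$ by (4.2). Since also $|W|\lesssim t^{-2}$, we conclude that $\langle H\psi,\psi\rangle+C_0\|\psi\|^2$ controls

$$\|\psi\|^2+t^{-2}\|g\|^2+\int_{\rm tube}\big(|\nabla_h\psi|^2+|\nabla_zg|^2\big)+\int_{\rm outside}|\nabla g|^2 .$$

The formula $c=\pi(\bar\Psi\psi)/\pi(|\Psi|^2)$ gives $\|c\|_{H^1}+\|\nabla_hg\|\lesssim\|\nabla_h\psi\|+\|\psi\|$. Finally,

$$\int m\varrho=M\langle\mu,A\rangle+O(t^{1/2}\mathsf e^2)-\int\xi\cdot\nabla\operatorname{Re}(\bar\Psi g),$$

and the last integral is $O(\mathsf e\,t^{-1}\|\xi\|)$. This proves (5.7) for small $t$.

**Derivative.** Let $H_1=[D,H]$. Its quadratic form is

$$\langle H_1\psi,\psi\rangle=\int-4\nabla^2S(\nabla\psi,\nabla\bar\psi)+(\Delta^2S+W_t+2\nabla S\cdot\nabla W)|\psi|^2 .$$

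Since $D-\partial_t$ is skew-adjoint, (5.2) gives

$$\partial_t\langle H\psi,\psi\rangle=\langle H_1\psi,\psi\rangle-2\operatorname{Re}\langle m\Psi+f,D\psi\rangle .$$

We also have

$$\varrho_t+2\operatorname{div}(\varrho\nabla S)=\operatorname{Re}\big(\bar\Psi D\psi+\psi\overline{D\Psi}\big)$$

and $\tau\|\psi\|^2=O(\mathsf e^2+\mathsf e\mathsf f)$. The terms $\int m\operatorname{Re}(\bar\Psi D\psi)$ and $\int m_t\varrho$ cancel in $\partial_t\mathcal E$. Using $\|D\Psi\|_\infty\lesssim t^{-1}$, we obtain

$$\tau\mathcal E=t\langle H_1\psi,\psi\rangle-4t\int m\operatorname{div}(\varrho\nabla S)+O(\mathsf e^2+\mathsf e\mathsf f).$$

Insert $\varrho=\operatorname{Re}c\,|\Psi|^2+\operatorname{Re}(\bar\Psi g)$. The second term becomes $\langle\mu',A\rangle+O(\mathsf e^2)$, with

$$h'=-4t^2\operatorname{div}(|\Psi|^2\nabla S)=\mathcal O(1).$$

It remains to prove that $t\langle H_1\psi,\psi\rangle=O(\mathsf e^2)$. By (4.3) this holds with $g$ in place of $\psi$.

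By (4.1), the function $tH_1\Psi=tD(H\Psi)-tH(D\Psi)$ has $L^2$ norm $O(t^{-1})$ on each disc. Moreover $\pi(\bar\Psi\,tH_1\Psi)=O(1)$, because $tD(H\Psi)=\mathcal O(1)$ and

$$\pi(\bar\Psi HD\Psi)=\pi\big(\overline{H_\perp\Psi}\,D\Psi\big)-\pi(\bar\Psi\Delta_hD\Psi)=O(1).$$

Now use the identity

$$t\langle H_1(c\Psi),\phi\rangle=\langle c\,tH_1\Psi,\phi\rangle-4\int t\nabla^2S\big(\nabla c,\ \Psi\nabla\bar\phi-\bar\phi\nabla\Psi\big).$$

For $\phi=g$, both terms are $O(\mathsf e^2)$. For $\phi=c\Psi$, the first term is $O(\|c\|^2)$. The second is then $O(\|c\|_{H^1}^2)$, since (4.1) gives $\pi(|\operatorname{Im}\bar\Psi\nabla\Psi|)\lesssim1$. ∎

### 5.3. Reduction to finitely many tangential modes

Let $K$ be large and let $Y$ be supported in $t<K^{-4}$. Define

$$(f_1,f_2)_K=\int t^{2K}\langle f_1,f_2\rangle\frac{dt}t,\qquad\|f\|_K^2=(f,f)_K,\qquad\mathcal N=\|\mathsf e\|_K+\|\mathsf f\|_K .$$

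The adjoint of $\tau$ is $-(\tau+2K)$. Hardy's inequality gives

$$K\|f\|_K\le\|\tau f\|_K,\qquad\|\xi/t\|_K\lesssim K^{-1}\mathcal N .$$

Put

$$\eta=K^{-9/10},\qquad Z=\zeta\big(t\sqrt{-\Delta_\Sigma}/\eta\big),\qquad\nu=Z\mu,\qquad\nu'=Z\mu'.$$

The operator $Z$ and its first two $\tau$-derivatives are bounded from $\|\cdot\|_{(-2)}$ to $L^2$, uniformly in $t$ and $K$. So (5.3) and (5.6) give

$$K\|\nu\|_K+\|\tau\nu\|_K+K\|\nu'\|_K+\|\tau\nu'\|_K+\|\tau^2\nu+c_0ZA\|_K\lesssim\mathcal N. \tag{5.9}$$

Also $\|(1-Z^2)A\|_{(1)}\lesssim\eta^{-1}\|tA\|_{H^1}\lesssim\eta^{-1}\mathsf e$. Together with (5.3) and (5.9), this yields

$$(\mu',A)_K=(\nu',ZA)_K+O\Big(\frac{\mathcal N^2}{K\eta}\Big)=c_0^{-1}\big((\tau+2K)\nu',\tau\nu\big)_K+O(K^{-1/10}\mathcal N^2).$$

In particular $|(\mu',A)_K|\lesssim\mathcal N^2$.

The same formula holds with $\mu,\nu$ in place of $\mu',\nu'$. In that case the term $\|\tau\nu\|_K^2$ is nonnegative, so

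$$(\mu,A)_K\ge-CK\|\nu\|_K\,\mathcal N-CK^{-1/10}\mathcal N^2 .$$

Insert (5.7) and (5.8) into the identity $\int t^{2K}(2K\mathcal E+\tau\mathcal E)\,dt/t=0$. We obtain

$$\mathcal N^2\lesssim K\|\nu\|_K\,\mathcal N+K^{-1/10}\mathcal N^2+\|\mathsf f\|_K^2. \tag{5.10}$$

Use the subscripts $\rm lo$ and $\rm hi$ for the spectral projections to $-\Delta_\Sigma\le K^8$ and $-\Delta_\Sigma>K^8$.

**Lemma 5.4.** $\|\nu_{\rm hi}\|_K\lesssim K^{-6/5}\mathcal N$.

*Proof.* Throughout this proof all functions are projected to the high modes. In particular $\|b\|_K\lesssim K^{-4}\mathcal N$.

Let $q=t(-\Delta_\Sigma/c_0)^{1/2}$. Then $\tau q=q$, and $q\lesssim\eta$ on the spectral support of $Z$. Put $\theta=q^2\tau\nu-Zb$.

Apply $Z$ to (5.5) and eliminate $ZA$ by (5.9). Since $t^{1/2}\le K^{-2}\le\eta^2$, we get

$$\|\tau\theta-\nu\|_K\lesssim\eta^2\mathcal N. \tag{5.11}$$

Let $(\tilde\nu,\tilde\theta,\tilde b)=t^K(\nu,\theta,Zb)$. Let a dot denote differentiation in $\log t$, and use the norm of $L^2(d\log t\,d\sigma)$. Then

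$$\tilde\theta=q^2(\dot{\tilde\nu}-K\tilde\nu)-\tilde b .$$

Expanding the square and integrating by parts gives the exact identity

$$\begin{aligned}
\|\tau\theta-\nu\|_K^2&=\|\dot{\tilde\theta}\|^2+\|K\tilde\theta+\tilde\nu\|^2+2\langle\tilde\theta,\dot{\tilde\nu}\rangle\\
&=\|\dot{\tilde\theta}\|^2+\|K\tilde\theta+\tilde\nu\|^2+2\|q\dot{\tilde\nu}\|^2+2K\|q\tilde\nu\|^2-2\langle\tilde b,\dot{\tilde\nu}\rangle .
\end{aligned}$$

The last term is $O(K^{-4}\mathcal N^2)$, hence $O(\eta^4\mathcal N^2)$. So (5.11) gives

$$\|K\tilde\theta+\tilde\nu\|+\|q\dot{\tilde\nu}\|+K^{1/2}\|q\tilde\nu\|\lesssim\eta^2\mathcal N .$$

Therefore

$$\|\tilde\nu\|\le\|K\tilde\theta+\tilde\nu\|+K\|q^2\dot{\tilde\nu}\|+K^2\|q^2\tilde\nu\|+K\|\tilde b\|\lesssim K^{3/2}\eta^3\mathcal N=K^{-6/5}\mathcal N .\qquad∎$$

By (5.10) and Lemma 5.4, for every sufficiently large $K$,

$$\|\mathsf e\|_K\lesssim K\|\mu_{\rm lo}\|_K+\|\mathsf f\|_K. \tag{5.12}$$

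### 5.4. The remaining modes

As $\lambda$ ranges over the spectrum of $-\Delta_\Sigma$, the functions $\mathsf d(\cdot,\lambda)$ have countably many zeros in total. Fix a large $K$ such that none lies on the line $\operatorname{Re}\kappa=1-K$. Constants may now depend on $K$.

We claim that $\|\mathsf e\|_K\le C_K\|\mathsf f\|_K$ whenever $Y$ is supported in a sufficiently short interval $(0,T_K)$. With Hardy's inequality, this proves Proposition 5.1.

**Extracting a limit.** Suppose the claim fails. Then there are $Y_j$, supported in $(0,1/j)$, with $\|\mathsf e_j\|_K>j\|\mathsf f_j\|_K$.

There are only finitely many low modes. By (5.12), after passing to a subsequence, there is one real normalized eigenfunction $\varphi$, with $-\Delta_\Sigma\varphi=\lambda\varphi$, such that

$$\|\mathsf e_j\|_K^2+j^2\|\mathsf f_j\|_K^2\le C\|\langle\mu_j,\varphi\rangle\|_K^2 .$$

In this subsection $s$ denotes $\log t$. By Fubini's theorem there are $s_j$ with

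$$0<\int\frac{e^{2Ks}(\mathsf e_j^2+j^2\mathsf f_j^2)}{\langle s-s_j\rangle^2}\,ds\le C'\int_{|s-s_j|<1}e^{2Ks}\langle\mu_j,\varphi\rangle^2ds .$$

Necessarily $s_j\to-\infty$. Translate $s_j$ to $0$, so that now $t=e^{s+s_j}\to0$ locally uniformly in $s$. Multiply $Y_j$ by a constant so that $\int_{-1}^1e^{2Ks}\langle\mu_j,\varphi\rangle^2ds=1$.

Then $\mathsf e_j$ is bounded, and $\mathsf f_j\to0$, in the space $\mathcal H=e^{-Ks}\langle s\rangle L^2(\mathbb R)$.

For $|y|<\delta/t$ define

$$\hat m_j=t\int_\Sigma m_j(t,\sigma,ty)\,\varphi\,d\sigma,\qquad\hat g_j=\int_\Sigma\operatorname{Re}(\bar\gamma g_j)(t,\sigma,ty)\,\varphi\,d\sigma,$$

and extend these by zero. Their $L^2_y$ norms are $O(\mathsf e_j)$. Along a subsequence:

- $\hat m_j,\hat g_j$ converge weakly to $\hat m,\hat g$ in $\mathcal H$ with values in $L^2_y$.
- $\langle b_j,\varphi\rangle$ and $\langle\mu_j,\varphi\rangle$ converge weakly to $\hat b,\hat\mu\in\mathcal H$.
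- By (5.3), the convergence to $\hat\mu$ is locally uniform. Hence $\hat\mu\ne0$.
- By (5.6), $\langle A_j,\varphi\rangle$ converges in distributions to some $\hat A\in\mathcal H+\partial_s^2\mathcal H$.

**The limit equations.** By (5.6), $\langle A_j,\mathbf a\cdot\nabla\varphi\rangle$ is bounded in distributions. So the term containing $\mathbf a$ in (5.4) tends to zero. Equations (5.4) and (5.5) and the definitions give

$$(\partial_s+1)\hat A=\lambda\hat b,\qquad\partial_s\hat b=-\hat\mu,\qquad\hat\mu=M^{-1}\langle\hat m,P^2\rangle,\qquad\langle\hat g,P\rangle=0. \tag{5.13}$$

Next let $\phi(y)$ be real, Schwartz and orthogonal to $P$. Put $\Theta=\chi\gamma\varphi\,t^{-1}\phi(y)$, and pair the first equation of (5.2) with $t\Theta$.

We have $\langle\psi,\Theta\rangle=O(t^{1/2}\mathsf e)$ and $tD\Theta=\mathcal O(t^{1/2})$. So the term containing $D\psi$ tends to zero in distributions. Also $t\langle H(c\Psi),\Theta\rangle=O(t\mathsf e)$, because $H\Psi=\mathcal O(1)$ and $\nabla_zc=0$. By (4.2), the limit equation is

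$$\langle\hat g,H_0\phi\rangle+\langle P\hat m,\phi\rangle=0.$$

Hence $2P\hat g=\mathcal K\hat m$.

Finally let $\phi\in C_c^\infty(\mathbb R^2)$ be even. Pair the equation $m_{tt}-\Delta m=2\Delta\varrho-\operatorname{div}F_2$ with $t\varphi\,\phi(y)$. The contribution of $\operatorname{Re}c\,|\Psi|^2$ is

$$2\langle A,\varphi\rangle\langle\Delta P^2,\phi\rangle+O(t^{1/2}\mathsf e).$$

Here, as in (4.4), the first-order corrections are odd in $y$ and integrate to zero. All other terms pass to the limit directly.

Replace $\hat m$ by its even part, which does not change $\hat\mu$. We have shown that

$$(\partial_s-1-y\cdot\nabla)(\partial_s-2-y\cdot\nabla)\hat m-\Delta\hat m=G,\qquad G:=\Delta\mathcal K\hat m+2\hat A\,\Delta P^2. \tag{5.14}$$

**The limit vanishes.** Equations (5.13) and (5.14) are invariant under translation in $s$. Convolve in $s$ with a smooth compactly supported function, chosen so that $\hat\mu$ stays nonzero. After multiplication by $e^{Ks}$, all unknowns are then smooth in $s$ and of polynomial growth.

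The function $t^{-1}\hat m(\log t,z/t)$ solves the planar wave equation on $t>0$, with source $t^{-3}G(\log t,z/t)$. It tends to zero in $L^2$ as $t\to\infty$. A free wave with that property is zero. So this function equals its Duhamel integral from $+\infty$:

$$\hat m(s,y)=\int_0^1\Omega_{G(s-\log r)}(1-r,ry)\,dr .$$

After multiplication by $e^{Ks}$, this is a convolution in $s$ with an exponentially decaying kernel of bounded operators on $L^2_y$.

Take the Fourier transform in $s$ in the sense of tempered distributions, with dual variable $\varsigma$. The convolution becomes multiplication by $R(\kappa)$, where $\kappa=1-K+i\varsigma$. Keeping the same letters for the transformed functions, (3.1) gives

$$\hat m=2\hat A\,\mathcal R(\kappa)\Delta P^2,\qquad\text{so that}\qquad\hat\mu=\Gamma(\kappa)\hat A .$$

From (5.13), $\kappa\hat A=\lambda\hat b$ and $(\kappa-1)\hat b=-\hat\mu$. Therefore $\mathsf d(\kappa,\lambda)\hat A=0$.

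The function $\mathsf d(\cdot,\lambda)$ is smooth and nonvanishing on this line. Hence $\hat A=0$ and $\hat\mu=0$, a contradiction. Proposition 5.1 is proved. ∎

## 6. The exact solution

For integers $k$ put

$$|Y|_k=\|w\|_{H^{k+2}}+\|\xi\|_{H^{k+2}}+\|\xi_t\|_{H^{k+1}},\qquad\|F\|_{\mathcal F^k}=\|F_1\|_{H^{k+2}}+\|F_2\|_{H^{k+1}} .$$

In this section $a$ denotes an exponent that may increase from line to line. It depends on the Sobolev indices but never on $K$.

### 6.1. High norms from low norms

**Lemma 6.1.** *Let $k\ge1$ and $l\ge0$. On compact subintervals of $(0,T_0]$, the Cauchy problem for $\mathcal LY=F$ with $F\in L^1\mathcal F^k$ is well posed in the norm $|\cdot|_k$. If the data vanish at $t_0$, then*

$$|Y(t)|_k\le C\left|\int_{t_0}^t\min(t,t')^{-a}\big(\|F(t')\|_{\mathcal F^k}+\|w(t')\|_{H^{-l}}\big)\,dt'\right|. \tag{6.1}$$

*Proof.* Put $m=\operatorname{div}\xi$ and $w^\sharp=(\Delta-1)w-Um$. Then

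$$(i\partial_t+\Delta-N)w^\sharp=(N-1)Um+[\Delta,N]w-i(Um)_t+\tfrac12(\Delta-1)F_1 .$$

Use the unknowns $(w^\sharp,\xi,\xi_t)\in H^k\times H^{k+2}\times H^{k+1}$, with $w=(\Delta-1)^{-1}(w^\sharp+Um)$. The system is then a bounded perturbation of the free Schrödinger and wave equations. This gives well-posedness.

Let $e_k$ be the Hilbert norm of this triple. Then

$$|Y|_k\lesssim e_k+t^{-a}|Y|_{k-1}.$$

In the energy estimate for $e_k$, the undifferentiated real potential $N$ drops out. The only other top-order terms are $U\operatorname{div}\xi_t$ and $\operatorname{Re}(\bar U\nabla w)$, whose coefficients are $O(t^{-1})$. Hence

$$|e_k'|\lesssim t^{-1}e_k+t^{-a}|Y|_{k-1}+\|F\|_{\mathcal F^k}.$$

By interpolation and Young's inequality, we may replace $|Y|_{k-1}$ by $|Y|_{-l-3}$ in both inequalities, at the cost of increasing $a$.

Duhamel's formula for the free wave equation bounds $\|\xi\|_{H^{-l}}+\|\xi_t\|_{H^{-l-1}}$ by the right side of (6.1). Duhamel's formula for the free Schrödinger equation then bounds $\|w\|_{H^{-l-1}}$ in the same way. So $|Y|_{-l-3}$ satisfies (6.1).

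Gronwall's inequality with coefficient $C/t$ costs only a fixed power of $t$, and (6.1) follows. ∎

### 6.2. A right inverse

**Proposition 6.2.** *Fix $k\ge1$. There is $a=a(k)$ with the following property. For each $K>a$ allowed by Proposition 5.1, there is a real-linear map $\mathcal G$ such that $Y=\mathcal GF$ solves $\mathcal LY=F$ on $(0,T_K)$ and*

$$\operatorname*{ess\,sup}_t\ t^{a-K}\big(|Y|_k+\|w_t\|_{H^k}\big)\le C_K\operatorname*{ess\,sup}_t\ t^{-K}\|F\|_{\mathcal F^k}.$$

*Proof.* Normalize the supremum on the right to $1$. Fix a small $\epsilon>0$, and take all time norms over $(\epsilon,T_K)$.

For $G\in C_c^\infty((\epsilon,T_K)\times\mathbb R^d)$, let $Y_G$ solve $\mathcal LY_G=G$ and vanish near $T_K$. Apply Proposition 5.1 to $(1-\zeta(t/\epsilon))Y_G$. The commutator with the cutoff is supported in $[\epsilon,2\epsilon]$, and its $H^1$ norm is $O(\epsilon^{-2}|Y_G|_1)$. On that interval, Lemma 6.1 gives

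$$|Y_G|_1\lesssim\epsilon^{-a}\big(\|G\|_{L^2H^3}+\|Y_G\|_{L^2H^{-k-2}}\big).$$

It follows that, uniformly in $\epsilon$,

$$\|t^KY_G\|_{L^2L^2}\le C_K\big(\|t^{K-a}G\|_{L^2H^3}+\epsilon^{K-a}\|Y_G\|_{L^2H^{-k-2}}\big).$$

Thus $(t^{K-a}G,\epsilon^{K-a}Y_G)\mapsto\langle F,Y_G\rangle$ is a bounded functional on a subspace of $L^2H^3\times L^2H^{-k-2}$. Apply the Riesz representation theorem on the closure of that subspace. We obtain $Y^\epsilon$ and $F^\epsilon$, linear in $F$, with

$$\langle F+F^\epsilon,Y_G\rangle=\langle Y^\epsilon,G\rangle,\qquad\|t^{a-K}Y^\epsilon\|_{L^2H^{-3}}+\epsilon^{a-K}\|F^\epsilon\|_{L^2H^{k+2}}\le C_K .$$

Let $\tilde Y$ solve $\mathcal L\tilde Y=F+F^\epsilon$ with zero data at $t=\epsilon$. By the symmetry of $\mathcal L$, we have $\langle\tilde Y,G\rangle=\langle F+F^\epsilon,Y_G\rangle$ for every $G$. Hence $\tilde Y=Y^\epsilon$.

Since $\epsilon\le t$, Lemma 6.1 with $l=3$ now gives $|Y^\epsilon(t)|_k\le C_Kt^{K-a}$, with a larger $a$. The equation gives a bound of the same kind for $\|w^\epsilon_t\|_{H^k}$.

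Extend $Y^\epsilon$ by zero to $(0,\epsilon)$. Let $\mathcal GF$ be its weak-$*$ limit along a fixed ultrafilter as $\epsilon\to0$. This limit is linear in $F$ and satisfies the stated bound. It solves $\mathcal LY=F$ because $F^\epsilon\to0$. ∎

### 6.3. Proof of Theorem 1

Fix an integer $k>\max(s,d/2)$. Choose $a$ as in Proposition 6.2, and so large that multiplication by $U$ or by $1-N$ has norm $O(t^{-a})$ on $H^{k+2}$. Then fix an admissible $K>3a+1$.

For $T\le T_K$, let $\mathcal X_T$ be the Banach space with norm

$$\operatorname*{ess\,sup}_{0<t<T}\ t^{a-K}\big(|Y|_k+\|w_t\|_{H^k}\big).$$

Extending sources by zero defines $\mathcal G$ on $(0,T)$, with a bound independent of $T$.

For $Y\in\mathcal X_T$ put $Q=(\Delta-1)^{-1}(w\operatorname{div}\xi)$. Since $H^k$ is an algebra,

$$\|Q\|_{H^{k+3}}+\|Q_t\|_{H^{k+2}}+\|\nabla|w|^2\|_{H^{k+1}}\lesssim t^{2K-2a}\|Y\|_{\mathcal X_T}^2,$$

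with the corresponding bounds for differences. Moreover,

$$\mathcal L(Q,0)=\big(2w\operatorname{div}\xi+2iQ_t+2(1-N)Q,\ \ 2\nabla\operatorname{Re}(\bar UQ)\big).$$

So (5.1) is solved by any fixed point of

$$Y\longmapsto(Q,0)-\mathcal G\Big(2\mathfrak r+2iQ_t+2(1-N)Q,\ \ \nabla|w|^2+2\nabla\operatorname{Re}(\bar UQ)\Big). \tag{6.2}$$

On the unit ball of $\mathcal X_T$, the quadratic part of the argument of $\mathcal G$ is $O(t^{2K-3a})$, hence $O(t^{K+1})$, in $\mathcal F^k$. Also $\mathfrak r=\mathcal O(t^\infty)$. Thus the map (6.2) has size and Lipschitz constant $O(T)$ on that ball. For small $T$ it has a unique fixed point there.

The pair $u=U+w$, $n=N+\operatorname{div}\xi$ solves (Z). Since $k\ge s+1$, the equations and interpolation give the stated continuity in time. We have $n_t=N_t+\operatorname{div}\xi_t\in C((0,T];\dot H^{-1})$, because $N$ is smooth with compact spatial support and $d\ge3$.

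Finally, $|Y(t)|_k\le t^{K-a}$. So (i) and (ii) follow from Proposition 4.1. ∎

### 6.4. Proof of Corollary 3

Use cylindrical coordinates $(r,\phi,x_3)$ on $\mathbb R^3$. Take $\Sigma=\{r=1,\ x_3=0\}$, the normal frame $(\mathbf e_r,\mathbf e_3)$, and $\gamma=e^{i\phi}$.

All coefficients in Section 3 are then independent of $\sigma$, and so are $p,v,\vartheta$. Hence $N$ and $e^{-i\phi}U$ are axisymmetric.

Let $\mathsf R_\theta$ be rotation by the angle $\theta$ about the $x_3$-axis. The action

$$(w,\xi)\mapsto\big(e^{-i\theta}\,w\circ\mathsf R_\theta,\ \ \mathsf R_\theta^{-1}\xi\circ\mathsf R_\theta\big)$$

commutes with $\mathcal L$ and preserves all the Sobolev norms used above. It therefore commutes with the Riesz representation defining $\mathcal G$, and with the map (6.2). The fixed point is thus invariant.

We obtain a solution as in Theorem 1 with $u=f(t,r,x_3)e^{i\phi}$ and with $n$ axisymmetric.

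The function $u^*(t,x)=u(t,x_1,-x_2,x_3)=fe^{-i\phi}$ solves the same linear Schrödinger equation as $u$, with potential $n$. Put

$$\mathbf E=\Big(\tfrac i2(u-u^*),\ \tfrac12(u+u^*),\ 0\Big)=f\,\mathbf e_\phi .$$

This field has the regularity of $u$ and satisfies

$$i\mathbf E_t+\Delta\mathbf E=n\mathbf E,\qquad\nabla\cdot\mathbf E=0,\qquad|\mathbf E|=|u| .$$

On divergence-free fields, $\nabla(\nabla\cdot)-\alpha\nabla\times\nabla\times$ equals $\alpha\Delta$. Therefore

$$\big(\alpha^{-1/2}\mathbf E,\ \alpha^{-1}n\big)(t/\alpha,x/\alpha)$$

is the required solution. ∎
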